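\documentclass[10pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\pp}{\mathbb{P}}
\newcommand{\af}{\mathbb{A}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\gm}{\mathbb{G}_m}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mbar}{\overline{M}}
\newcommand{\ubar}{\overline{U}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\SH}{\operatorname{SH}}
\newcommand{\Thom}{\operatorname{Th}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\vir}{\operatorname{vir}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

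\begin{document}
\title[Quantum periods and motivic Lefschetz theorem]
{Quantum Periods and a Motivic Lefschetz Hyperplane Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a Fano manifold of index at least two and $Z\subset X$ an arbitrary closed subscheme. If one coefficient of the series appearing in the quantum Lefschetz theorem is non-zero modulo a prime $p$, then $X$ and $Z$ have the same mod $p$ motivic cohomology in an explicit range of weights. For $X=\pp^N$ and large $p$ this is the range of the Ax--Katz theorem. In particular, it controls the $p$-torsion in the Chow groups of smooth complete intersections under a bound linear in the degrees.
\end{abstract}

\maketitle

\emph{Notation.}
\begin{list}{$\bullet$}{}
\item Schemes are quasi-projective over a perfect field $k$, and $p$ is a prime invertible in $k$. Whenever Gromov--Witten invariants occur, $k=\cc$.
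\item Chow groups have \emph{integer} coefficients. Equivariant Chow groups are those of \cite{EG}.
\item $\SH(S)$ is the stable motivic homotopy category of $S$, with its six operations \cite{CD1}. Its unit is $\one_S$, and $T=S^{2,1}$. The symbol $\Sigma^\infty$ is often omitted.
\item $\HH\in\SH(k)$ is the motivic cohomology spectrum with coefficients in $\ff_p$, and $\HH_S$ is its pull-back to $S$. For $g:S\to\operatorname{Spec}k$,
\[
H^{a,b}(S):=[\one_S,\Sigma^{a,b}\HH_S],\qquad
H^{a,b}_c(S):=[\one_k,\Sigma^{a,b}g_!\HH_S].
\]
The integer $b$ is the \emph{weight}. For smooth $S$, $H^{a,b}(S)$ is the higher Chow group $\CH^b(S,2b-a;\ff_p)$, so $H^{2b,b}(S)=\CH^b(S)/p$. For singular $S$ it is cdh motivic cohomology \cite{CD2}.
\item $P:=\prod_i\pp^{n_i}$, and $h_i$ is the hyperplane class of the $i$-th factor.
\item $\hbar$ generates $\CH^*_{\gm}(pt)$. It is normalized so that the origin in the line of weight $m$ has class $m\hbar$.
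\item $\psi$ is the cotangent class on $\mbar_{0,1}(X,\beta)$.
\end{list}

\section{Introduction}

\subsection{Statement of the main results}
Let $X\subset P$ be a smooth complex projective variety. For a curve class $\beta\neq0$ put
\begin{equation}\label{e:gamma}
\gamma_\beta:=\int_{[\mbar_{0,1}(X,\beta)]^{\vir}}\psi^{\la c_1(X),\beta\ra-2}\,\ev^*[pt]\ \in\qq .
\end{equation}
These numbers form the component of the $J$-function along $1\in H^0(X)$, known as the \emph{quantum period} of $X$.

Let $f_1,\dots,f_r$, $r\ge1$, be multihomogeneous polynomials on $P$, of positive degree in each group of variables. Let $L_1,\dots,L_r$ be the corresponding line bundles on $X$, and set
\[
E:=\bigoplus_jL_j,\qquad Z:=X\cap\{f_1=\dots=f_r=0\}.
\]
Nothing is assumed about the singularities or the dimension of $Z$.

\begin{theorem}\label{t:1}
Assume that $\la c_1(X),C\ra\ge2$ for every rational curve $C\subset X$, as is the case for a Fano manifold of index at least two. Let $p>\la c_1(L_j),\beta\ra$ for all $j$. Then $\gamma_\beta\in\zz_{(p)}$. If $\gamma_\beta\not\equiv0\pmod p$, the restriction
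\[
H^{a,b}(X)\longrightarrow H^{a,b}(Z)
\]
is an isomorphism for all $a$ and all
\[
b<\frac{\la c_1(X)-c_1(E),\beta\ra}{p-1}.
\]
\end{theorem}

For projective space the hypothesis on $\gamma_\beta$ is automatic. The result then holds over any perfect field, and also for inhomogeneous equations. Given positive integers $d_1,\dots,d_r$, we write $d:=\max d_j$ and $D:=\sum d_j$.

\begin{theorem}\label{t:2}
Let $f_1,\dots,f_r\in k[x_1,\dots,x_n]$ have degrees at most $d_1,\dots,d_r$. Assume $n>D$ and $p>d$, and put
\[
\kappa_p:=\frac{n-D}{p-1}\Bigl\lfloor\frac{p-1}{d}\Bigr\rfloor .
\]
\begin{enumerate}
\item The zero scheme $Z\subset\af^n$ satisfies $H^{a,b}_c(Z)=0$ for all $a$ and all $b<\kappa_p$.
\item If $f_j$ is homogeneous of degree $d_j$ for each $j$, the zero scheme $Z\subset\pp^{n-1}$ satisfies $H^{a,b}(\pp^{n-1})\cong H^{a,b}(Z)$ for all $a$ and all $b<\kappa_p$.
\end{enumerate}
\end{theorem}

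If $p\equiv1\pmod d$, then $\kappa_p=(n-D)/d$, the bound of Ax and Katz. In general $\lfloor(p-1)/d\rfloor\ge(p-d)/d$. Hence the same integers $b$ are allowed as soon as $p>(d-1)(n-D)+1$, and $\kappa_p\ge(n-D)/(2d-1)$ for every $p>d$.

For smooth $Z$ the theorems have the following meaning for algebraic cycles.

\begin{corollary}\label{c:1}
\textbf{1.} Suppose that $Z$ is smooth and that the weight $j$ is in the range of Theorem~\ref{t:1}, or of Theorem~\ref{t:2}(2) with $X=\pp^{n-1}$. Then $\CH^j(X)\to\CH^j(Z)$ is bijective modulo $p$ and surjective on $p$-torsion. Its kernel is $p$-divisible and its cokernel is uniquely $p$-divisible.

\textbf{2.} Let $Y\subset\pp^N$ be a smooth complete intersection of type $(d_1,\dots,d_r)$ with $N\ge D+jd$. If $p\equiv1\pmod d$ or $p>(d-1)(N+1-D)+1$, then $\CH^j(Y)$ has no $p$-torsion and $\CH^j(Y)/p=\ff_p\cdot h^j$. If $N\ge D+j(2d-1)$, this holds for every $p>d$.
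\end{corollary}

\begin{proof}
For smooth $S$ the Bockstein map $H^{2j-1,j}(S)\to\CH^j(S)[p]$ is surjective. So the isomorphisms in bidegrees $(2j,j)$ and $(2j-1,j)$ give the first assertion. The statements on the kernel and cokernel hold for any homomorphism of abelian groups which is bijective modulo $p$ and surjective on $p$-torsion. Part 2 is the case $X=\pp^N$.
\end{proof}

For other $X$, a coefficient which is non-zero modulo $p$ can be found from a differential equation. Let $X\subset\pp^N$ be a Fano manifold with $\operatorname{Pic}X=\zz h$ and $c_1(X)=\iota h$, $\iota\ge2$. By the quantum differential equation \cite{G1}, the series $1+\sum_{\beta\ne0}\gamma_\beta q^{\la h,\beta\ra}$ is annihilated by an operator
\begin{equation}\label{e:op}
\sum_{i=0}^Iq^iR_i\Bigl(q\frac{d}{dq}\Bigr),\qquad R_i\in\zz[s],\quad R_I\ne0 .
\end{equation}

\begin{corollary}\label{c:2}
Suppose that the roots of $R_I$ are rational with denominators at most $m$, where $m=1$ if $R_I$ is constant. Then the following holds for all but finitely many $p$. For every $Z\subset X$ cut out by forms of degrees $d_1,\dots,d_r$,
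\[
H^{a,b}(X)\cong H^{a,b}(Z)\qquad\text{for all $a$ and all }\ b<\frac{\iota-D}{\max(d,m)} .
\]
\end{corollary}

\begin{corollary}\label{c:3}
Let $X$ be a smooth projective toric variety satisfying the assumption of Theorem~\ref{t:1}, and $Z\subset X$ any effective ample divisor. Let $\beta\neq0$ be non-negative on all toric divisors. For all but finitely many $p$, one has $H^{a,b}(X)\cong H^{a,b}(Z)$ for all $a$ and all $b<\la c_1(X),\beta\ra/\la Z,\beta\ra-1$.
\end{corollary}

\begin{remark}
Take the operator \eqref{e:op} of minimal order. The roots of $R_I$ are then the exponents of its regular part at $q=\infty$. They are always rational, because the regularized monodromy of the quantum connection is quasi-unipotent (\cite{Ch}; see also \cite{PS}). If quantum multiplication by $h$ is invertible, there is no regular part and $m=1$. This applies to the Grassmannians $Gr(s,n)$ with $n$ prime, where the eigenvalues are sums of $s$ distinct $n$-th roots of $\pm1$.
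\end{remark}

\begin{remark}
The strict inequalities cannot be relaxed in general. For a smooth complex quadric of dimension $2j$, Theorem~\ref{t:2} gives $b<j$, and $\CH^j$ has rank two. For a smooth section of $Gr(2,5)$ by three hyperplanes, Corollary~\ref{c:2} gives $b<2$, and the rank of $\CH^2$ drops from two to one.
\end{remark}

\subsection{Relation to the Lefschetz conjecture for Chow groups}
For a smooth complete intersection $Y\subset\pp^N$ one expects $\CH^j(Y)_\qq=\qq$ when $2j<\dim Y$. The question goes back to Hartshorne \cite{Ha}; see also \cite{Pa}. Beyond divisors, the standard approach is the decomposition of the diagonal \cite{BS}, which treats $j=2$ for Fano $Y$. To go further, one covers $Y$ by linear spaces \cite{Pa,ELV,Ot,HI}. For a hypersurface and fixed $j$, this requires $N$ to grow like $d^{\,j-1}$.

Cohomology behaves well in a much larger range. The number of points over $\ff_q$ of a scheme as in Theorem~\ref{t:2}(1) is divisible by $q^{\lceil(n-D)/d\rceil}$ \cite{Ax,Ka}. The same exponent bounds the Hodge type, with no hypothesis on singularities \cite{DD,ENS}. For singular hypersurfaces the first power of $q$ was explained by algebraic cycles in \cite{BEL}.

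Theorem~\ref{t:2} is the counterpart of these results for motivic cohomology with finite coefficients, and Theorem~\ref{t:1} identifies what replaces the Ax--Katz exponent when the ambient space is not $\pp^N$. These statements are not consequences of the topological Lefschetz theorem. Motivic and \'etale cohomology agree for $a\le b$, but Chow groups lie at $a=2b$, and $\CH^2/p$ of a smooth complex projective variety can be infinite \cite{To}.

We stress what is \emph{not} proved. The conjecture with rational coefficients does not follow, since a uniquely divisible cokernel is not excluded. In characteristic zero it would follow in our range from the conjectural finite generation of Chow groups over finitely generated fields. We also obtain nothing for $p\le d$, and nothing on cycles of small dimension.

\subsection{Relation to quantum cohomology}
The quantum Lefschetz hyperplane theorem of Y.-P.~Lee \cite{Lee}, which extends the mirror theorem \cite{G1}, compares the $J$-function of a smooth complete intersection in $X$ with the series whose terms are
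\[
J_X(\beta)\prod_j\prod_{m=1}^{\la c_1(L_j),\beta\ra}(c_1(L_j)+m\hbar).
\]
(We have removed the common factor $c_{\rm top}(E)$.) The component of this term in $H^0(X)$ is
\[
\gamma_\beta\,\prod_j\la c_1(L_j),\beta\ra!\ \cdot\ \hbar^{-\la c_1(X)-c_1(E),\beta\ra}.
\]
The hypothesis of Theorem~\ref{t:1} says that this coefficient is a unit at $p$, and the exponent of $\hbar$ gives the range of weights.

The proof runs as follows. Let $U$ be the affine cone over $X$ with the cone over $Z$ removed. In the linear sigma model we consider the polynomial curves $x(z)$ along which every $f_j$ is constant. Such a curve stays in $U$ once it starts there. Given $\alpha\in H_c^{a,b}(U)$, we insert $\alpha$ at the $p$-th roots of unity, $\mu_p$-equivariantly, and push forward along $x\mapsto x(0)$. If the family of curves is large, the result has weight smaller than $b$, so it vanishes by induction. Restricting to the constant curves shows, on the other hand, that the result determines $\alpha$ times the coefficient above.

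This operation is a motivic, compactly supported version of the quantum Steenrod operations of Fukaya \cite{Fu} and Wilkins \cite{Wi}. Seidel and Wilkins \cite{SW} showed that in low degrees those operations are computed by the solution of the quantum differential equation, which is what suggests the role of $\gamma_\beta$. An algebraic version in the $K$-theory of quasimaps is due to Bai and J.~H.~Lee \cite{BL}. The underlying power operation is Voevodsky's \cite{V2}, in the form given by the norms of Bachmann and Hoyois \cite{BH}. The new point is the use of these operations to prove vanishing of motivic cohomology.

\section{Polynomial curves and graph space}

\emph{In this section and the next, $k$ contains the $p$-th roots of unity, and $G:=\mu_p\subset\gm$.}

\subsection{Multidegrees}
Let $U$ be a smooth irreducible variety with trivial $\gm$-action, $V$ a representation of $\gm$, and $M\subset U\times V$ an invariant closed subscheme. A class $\xi\in\CH^{\gm}_{\dim U+e}(M)$ is said to have \emph{relative dimension} $e$. Its image in $\CH^*_{\gm}(U\times V)=\CH^*(U)[\hbar]$ has the form
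\begin{equation}\label{e:mdeg}
(\deg\xi)\,\hbar^{\nu}+\sum_{i\ge1}\xi_i\,\hbar^{\nu-i},\qquad \nu:=\dim V-e,\quad\xi_i\in\CH^i(U).
\end{equation}
The integer $\deg\xi$ is the \emph{multidegree} of $\xi$. It can be computed on any non-empty open subset of $U$, or on the fibre over a rational point.

We index the factors of $U^p$ by the elements of $G$, so that $G$ permutes them cyclically.

\begin{definition}
$U$ is \emph{$(p,e)$-ruled} if there exist $V$, $M$ and $\xi$ as above such that
\begin{enumerate}
\item $\xi$ has relative dimension $e$ and $p\nmid\deg\xi$;
\item $M$ contains $U\times\{0\}$, and there is a $G$-equivariant closed embedding $\epsilon:M\to U^p$ which restricts to the diagonal on $U\times\{0\}$.
\end{enumerate}
\end{definition}

\subsection{Curves along which the equations are constant}\label{ss:curves}
Let $A=\bigoplus_iA_i$ be a finite-dimensional vector space and let $\delta_i\ge0$ be integers. Put
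\begin{equation}\label{e:V}
V:=\bigoplus_i\bigoplus_{m=1}^{\delta_i}A_iz^m .
\end{equation}
Then $A\times V$ is the space of polynomial maps $x(z)=(x_i(z))$ with $\deg x_i\le\delta_i$, and the projection to $A$ is $x\mapsto x(0)$. The group $\gm$ acts by $x(z)\mapsto x(\lambda z)$.

\begin{proposition}\label{p:1}
Let $\widehat X\subset A$ be a closed subvariety. Let $f_1,\dots,f_r$ be polynomials on $A$ such that $\deg f_j(x(z))\le\ell_j$ for all $x\in A\times V$. Assume that all $\delta_i$ and $\ell_j$ are less than $p$, and that
\[
U:=\widehat X\setminus\{f_1=\dots=f_r=0\}
\]
is smooth and non-empty. Let $N\subset U\times V$ be an invariant closed subset of pure dimension $\dim U+e_0$, consisting of curves contained in $\widehat X$. If $p\nmid\deg[N]$, then $U$ is $(p,e_0-\sum\ell_j)$-ruled.
\end{proposition}

\begin{proof}
Let $M'\subset A\times V$ be the closed set of those $x$ for which
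\[
x(z)\in\widehat X\quad\text{and}\quad f_j(x(z))=f_j(x(0))\qquad\text{for all $z$ and $j$},
\]
with its reduced structure. Put $M:=M'\cap(U\times V)$. It contains the constant curves $U\times\{0\}$.

Since $\delta_i<p$, the $G$-equivariant linear map
\[
\epsilon:A\times V\to A^p,\qquad x\mapsto(x(\zeta))_{\zeta\in G},
\]
is injective. For $x\in M'$ the conditions $x(0)\in U$ and $\epsilon(x)\in U^p$ are equivalent, because each $f_j$ is constant along $x$. Thus $M=M'\cap\epsilon^{-1}(U^p)$, and $\epsilon:M\to U^p$ is a closed embedding. On constant curves it is the diagonal.

Write $f_j(x(z))-f_j(x(0))=\sum_{m=1}^{\ell_j}f_{j,m}(x)z^m$. Each $f_{j,m}$ is an equivariant map to the line of weight $m$. Let $\xi$ be the refined intersection of $[N]$ with the zero loci of all the $f_{j,m}$. It is supported on $M$, has relative dimension $e_0-\sum\ell_j$, and
\[
\deg\xi=\deg[N]\cdot\prod_j\ell_j!\,,
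\]
which is prime to $p$.
\end{proof}

\subsection{Virtual localization on graph space}\label{ss:graph}
Now let $X\subset P$ be a smooth complex projective variety. Put $A_i:=\cc^{n_i+1}$ and $\delta_i:=\la h_i,\beta\ra$, and define $V$ by \eqref{e:V}. Let $\widehat X^\circ\subset\prod(A_i\setminus0)$ be the preimage of $X$. It is a torsor over $X$ under a split torus. Let $\widehat X$ be its closure in $A$.

Let $N^\circ_\beta\subset\widehat X^\circ\times V$ be the locally closed set of those $x$ for which each $x_i(z)$ is nowhere zero and of degree exactly $\delta_i$, and the induced morphism $\pp^1\to P$ is a free rational curve in $X$ of class $\beta$. It is smooth over $\widehat X^\circ$ of relative dimension $\la c_1(X),\beta\ra$ \cite[II.3.5]{Ko}. Let $N_\beta$ be its closure in $\widehat X^\circ\times V$.

The next proposition is the graph space computation of \cite{G1,Lee}, carried out over a general point of $X$. For flag varieties this description of the $J$-function is due to Braverman \cite{Br}.

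\begin{proposition}\label{p:2}
If $\la c_1(X),C\ra\ge2$ for every rational curve $C\subset X$, then
\[
\deg[N_\beta]=\gamma_\beta\prod_i(\delta_i!)^{n_i+1}.
\]
In particular $\gamma_\beta\ge0$, with strict inequality if $\beta$ is the class of a free rational curve.
\end{proposition}

\begin{proof}
Put $e_0:=\la c_1(X),\beta\ra$. Choose a general $x_0\in\widehat X^\circ$, with image $y\in X$. Every rational curve through $y$ whose degree is at most that of $\beta$ is free \cite[II.3.10--11]{Ko}. The fibre of $N_\beta\setminus N^\circ_\beta$ over $x_0$ has dimension less than $e_0$. Hence $\deg[N_\beta]$ is the multidegree of the closure $F\subset V$ of the fibre of $N^\circ_\beta$ over $x_0$.

Consider the graph space $\mbar_{0,0}(X\times\pp^1,(\beta,1))$. Let $\mathcal G$ be the locally closed substack of maps which have no unparameterized component over $0\in\pp^1$ and take the value $y$ there. It carries a virtual class of dimension $e_0$, obtained by refined pull-back along $\{y\}\to X$.

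By Givental's main lemma (\cite{G1}; see \cite[\S2.1]{Lee}), there is an equivariant morphism from the graph space to the linear sigma model $\prod_i\pp(A_i\otimes\cc[z]_{\le\delta_i})$. It retains the parameterized component and replaces each tree of unparameterized components by a base point of the same degree. The locus of the target on which $x_i(0)\ne0$ for all $i$ and $[x(0)]=y$ is identified with $\{x_0\}\times V$, and its preimage is $\mathcal G$. We obtain a proper equivariant morphism $v:\mathcal G\to V$.

We claim that
\begin{equation}\label{e:push}
v_*[\mathcal G]^{\vir}=[F].
\end{equation}
A point of $\mathcal G$ with irreducible domain is a free curve $f$, so $H^1(\pp^1,f^*T_X(-1))=0$. On this open set the virtual class is the fundamental class and $v$ is an embedding. Any other point has $s\ge1$ unparameterized trees and a parameterized component of some class $\beta'$, which is constant or free. Its image depends only on that component and on the positions and degrees of the trees. Each tree has anticanonical degree at least $2$, so these images form a set of dimension at most
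\[
\la c_1(X),\beta'\ra+s\le e_0-s<e_0 .
\]
This proves \eqref{e:push}.

A fixed point of $\mathcal G$ consists of a constant parameterized component and one tree over $\infty$. So the fixed locus is $\ev^{-1}(y)\subset\mbar_{0,1}(X,\beta)$. It is mapped to $0\in V$, and its virtual normal bundle has Euler class $\hbar(\hbar-\psi)$. Virtual localization \cite{GP} gives
\[
v_*[\mathcal G]^{\vir}=[0]\cdot\int_{[\mbar_{0,1}(X,\beta)]^{\vir}}\frac{\ev^*[pt]}{\hbar(\hbar-\psi)}
=\prod_i(\delta_i!)^{n_i+1}\hbar^{\dim V}\cdot\gamma_\beta\,\hbar^{-e_0}.
\]
Comparison with \eqref{e:push} proves the formula. For the last assertion, note that all weights of $V$ are positive, so every non-empty invariant subvariety has positive multidegree.
\end{proof}

\section{Power operations with compact support}

The purpose of this section is to prove the following.

\begin{theorem}\label{t:3}
If $U$ is $(p,e)$-ruled, then $H^{a,b}_c(U)=0$ for all $a$ and all $b<e/(p-1)$.
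\end{theorem}

\subsection{Results from motivic homotopy theory}
Besides the six operations and the Thom isomorphism for $\HH$-modules, we use four known facts.

\medskip
\textbf{(A)} \emph{Negative weights.} $H_c^{a,b}(U)=0$ for $b<0$. Indeed, this group is $\operatorname{Hom}(M^c(U),\ff_p(b)[a])$, and the motive with compact support $M^c(U)$ is effective after inverting the exponential characteristic (\cite[\S8]{CD2}, \cite{Ke}).

\medskip
\textbf{(B)} \emph{Eilenberg--MacLane spaces.} Let $K_c:=\Omega^\infty\Sigma^{2c,c}\HH$, $c>0$, and let $\tau_c:K_c\to T^c\wedge\HH$ be the tautological class. Then $\widetilde H^{2c,c}(K_c)=\ff_p\cdot\tau_c$ \cite[Proposition 3.7]{V2}.

\medskip
\textbf{(C)} \emph{Norms} \cite[\S\S3--5 and \S14]{BH}. A finite \'etale cover $\pi:S'\to S$ induces symmetric monoidal functors $\pi_\otimes$ from pointed motivic spaces, or spectra, over $S'$ to those over $S$. They commute with $\Sigma^\infty$, with sifted colimits and with base change. For $Y$ smooth and quasi-projective over $S'$ one has $\pi_\otimes(Y_+)=(R_\pi Y)_+$, where $R_\pi$ is the Weil restriction. For a vector bundle $\mathcal V$ one has $\pi_\otimes\Thom(\mathcal V)=\Thom(R_\pi\mathcal V)$. Finally, $\HH$ is a normed spectrum. In particular, for $S$ smooth over $k$ there is a unital map $\pi_\otimes\HH_{S'}\to\HH_S$.

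The diagonals $Y\to R_\pi\pi^*Y$ extend by sifted colimits to a natural transformation
\[
\Delta:\mathcal Y\to\pi_\otimes\pi^*\mathcal Y
\]
on pointed motivic spaces over $S$, compatible with smash products and base change.

\medskip
\textbf{(D)} \emph{The classifying space} \cite[\S6]{V2}. For an integer $w>0$ let $W:=\af^w\setminus0$ with the scalar action of $G$, and let $\pi:W\to B:=W/G$. The variety $B$ is the complement of the zero section in $\mathcal O_{\pp^{w-1}}(-p)$, whose Euler class vanishes modulo $p$. Hence $\HH\wedge B_+$ is a free $\HH$-module. For every $\HH$-module $\mathcal F$ over $k$, this gives
\begin{equation}\label{e:kunneth}
[B_+,\Sigma^{*,*}\mathcal F]=\bigoplus_{0\le i<w}\Bigl([\one,\Sigma^{*,*}\mathcal F]\,\hbar^i\ \oplus\ [\one,\Sigma^{*,*}\mathcal F]\,u\hbar^i\Bigr),
\end{equation}
where $\hbar$ and $u$ have bidegrees $(2,1)$ and $(1,1)$. The bundle $\rho:=R_\pi\af^1$ on $B$ is a sum of line bundles with first Chern classes $0,\hbar,\dots,(p-1)\hbar$.

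\medskip
For a $G$-scheme $M$ let $g:M_G:=(M\times W)/G\to B$ be the projection, and put
\[
C(M):=g_!\HH_{M_G}\in\SH(B).
\]
This is an $\HH_B$-module, contravariant for equivariant closed embeddings. If $G$ acts trivially on $U$, then $C(U)$ is pulled back from $k$. So by \eqref{e:kunneth}, every element of $[\one_B,\Sigma^{*,*}C(U)]$ has a unique expansion in the $\hbar^i$ and $u\hbar^i$, with coefficients in $H_c^{*,*}(U)$.

\subsection{The external $p$-th power}\label{ss:power}
Let $\alpha\in H^{a,b}_c(U)$, and choose a projective compactification $U\subset\ubar$. We regard $U$ as a smooth $\ubar$-scheme. Then $\alpha$ is a map $\one\to U_+\wedge\Sigma^{a,b}\HH$ in $\SH(\ubar)$. The spectrum $\HH$ is the colimit of the $\Sigma^{-2c,-c}K_c$, and spheres are compact. So for large $c$, the class $\alpha$ is represented by a map of pointed motivic \emph{spaces} over $\ubar$,
\[
\tilde\alpha:\sigma\longrightarrow U_+\wedge K_c,\qquad\sigma:=S^{2c-a,\,c-b}
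\]
\cite[Theorem 5.2]{V1}. Here $\sigma$ and $K_c$ are pulled back from $k$. We fix $c$ and $\tilde\alpha$, and only then choose $w>pc$.

Over $B$, put $\sph:=\pi_\otimes\sigma$. Facts (B) and (C) and the Thom isomorphism give a map
\[
\phi:\pi_\otimes K_c\longrightarrow\pi_\otimes T^c\wedge\pi_\otimes\HH_W\longrightarrow\Thom(\rho^{\oplus c})\wedge\HH_B\cong\Sigma^{2pc,pc}\HH_B .
\]
The cover $\ubar^p\times W\to(\ubar^p)_G$ is a base change of $\pi$. Pull $\tilde\alpha$ back to $\ubar^p\times W$ from the factor indexed by $1\in G$, and take the norm along this cover. The Weil restriction of the open set $U\times\ubar^{p-1}\times W$ is the open set $(U^p)_G$. After composing with $\phi$, we therefore get a map
\[
\sph\longrightarrow\bigl((U^p)_G\bigr)_+\wedge\pi_\otimes K_c\longrightarrow\bigl((U^p)_G\bigr)_+\wedge\Sigma^{2pc,pc}\HH
\]
over $(\ubar^p)_G$. Since $(\ubar^p)_G$ is proper over $B$, its adjoint is a map in $\SH(B)$,
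\[
\alpha^{\boxtimes p}:\sph\longrightarrow\Sigma^{2pc,pc}C(U^p).
\]
We shall not need it to be independent of the choices. Restricting to the diagonal $U\subset U^p$ and composing with $\Delta:\sigma\to\sph$, we obtain
\[
\operatorname{St}(\alpha):\sigma\longrightarrow\Sigma^{2pc,pc}C(U).
\]

The first lemma is Voevodsky's identity $P^0=\operatorname{id}$, with compact supports.

\begin{lemma}\label{l:1}
The expansion of $\operatorname{St}(\alpha)$ involves only $\hbar^i$ and $u\hbar^i$ with $i\le pc$. The coefficient of $\hbar^{(p-1)c}$ is $\lambda\alpha$ for some $\lambda\in\ff_p^\times$.
\end{lemma}

\begin{proof}
Over the diagonal $\ubar\times B\subset(\ubar^p)_G$ the cover becomes $\ubar\times W\to\ubar\times B$. Norms commute with base change, so the norm used above restricts to $\pi_\otimes\pi^*\tilde\alpha$. As $U$ is open in $\ubar$, the map $\Delta:U_+\to\pi_\otimes\pi^*U_+$ is an isomorphism. Naturality of $\Delta$ now gives
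\begin{equation}\label{e:nat}
\operatorname{St}(\alpha)=(\operatorname{id}_{U_+}\wedge\,\Phi)\circ\tilde\alpha,\qquad
\Phi:=\phi\circ\Delta\in\widetilde H^{2pc,pc}(K_c\wedge B_+).
\end{equation}
By \eqref{e:kunneth} we may write $\Phi=\sum_i(\Phi_i\hbar^i+\Phi_i'u\hbar^i)$ with $\Phi_i,\Phi'_i\in\widetilde H^{*,*}(K_c)$. A motivic space over $k$ has no cohomology of negative weight, so only $i\le pc$ occur. The class $\Phi_{(p-1)c}$ has bidegree $(2c,c)$, hence equals $\lambda\tau_c$ by (B).

To find $\lambda$, restrict along the unit $T^c\to K_c$. Since the norm map of $\HH$ is unital, $\phi$ restricts to the Thom class of $\rho^{\oplus c}$. The map $\Delta:T^c\to\Thom(\rho^{\oplus c})$ is induced by the inclusion of the trivial summands. Thus $\Phi$ restricts to the generator of $\widetilde H^{2c,c}(T^c)$ multiplied by the Euler class
\[
e(\rho/\mathcal O)^c=\bigl((p-1)!\bigr)^c\,\hbar^{(p-1)c}.
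\]
So $\lambda\neq0$, and the lemma follows from \eqref{e:nat}.
\end{proof}

The second lemma says that the source $\sph$ has weight $p(c-b)$.

\begin{lemma}\label{l:2}
Suppose that $H^{*,b'}_c(U)=0$ for all $b'<b$. Then $[\sph,\Sigma^{i,j}C(U)]=0$ for all $i$ and all $j<p(c-b)+b$.
\end{lemma}

\begin{proof}
Let $\mathcal T\subset\SH(B)$ be the thick subcategory generated by $\one_B$ and $W_+$; no Tate twists are allowed. It is closed under smash products, since $W\times_BW$ is a disjoint union of copies of $W$. It is closed under duals, since a finite \'etale $B$-scheme is self-dual.

The circle $S^1$ is the realization of the simplicial finite pointed set $\Delta^1/\partial\Delta^1$. By (C), $\pi_\otimes S^1$ is the realization of the simplicial $G$-set $(\Delta^1/\partial\Delta^1)^{\wedge p}$, twisted by the torsor $W$. This simplicial set has finitely many non-degenerate simplices, and each orbit of them is a point or free. The skeletal filtration therefore shows that $\pi_\otimes S^1\in\mathcal T$. This object is invertible, so all its powers, positive or negative, lie in $\mathcal T$.

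Stably $\sigma=T^{c-b}\wedge(S^1)^{\wedge(2b-a)}$, whence
\[
\sph=\Thom(\rho^{\oplus(c-b)})\wedge(\pi_\otimes S^1)^{\wedge(2b-a)}.
\]
By the Thom isomorphism, it suffices to show that $[\mathcal Q,\Sigma^{*,j'}C(U)]=0$ for $\mathcal Q\in\mathcal T$ and $j'<b$. We may take $\mathcal Q$ to be one of the two generators. For $\mathcal Q=\one_B$ use \eqref{e:kunneth}. For $\mathcal Q=W_+$ use the splitting $\HH\wedge W_+=\HH\oplus\Sigma^{2w-1,w}\HH$ over $k$. In both cases the group is a sum of groups $H_c^{*,b'}(U)$ with $b'\le j'$, and these vanish.
\end{proof}

\subsection{Proof of Theorem~\ref{t:3}}
We argue by induction on $b$. The case $b<0$ is (A). Assume that $(p-1)b<e$ and that $H_c^{*,b'}(U)=0$ for all $b'<b$. Let $\alpha\in H_c^{a,b}(U)$.

Let $V$, $M$, $\xi$, $\epsilon$ be as in the definition, and $\nu:=\dim V-e$. Choose $c$ as in \S\ref{ss:power}. Then choose $w>pc+\nu$, so large that $(M\times W)/\gm$ computes the equivariant Chow group containing $\xi$.

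Let $i:M_G\to Y:=(U\times V)_G$ be the inclusion; the variety $Y$ is smooth. The flat pull-back of $\xi$ to $M_G$ is a cycle class of codimension $\nu$ in $Y$. It defines a class with support,
\[
\theta\in H^{2\nu,\nu}_{M_G}(Y)=[i_*\one,\Sigma^{2\nu,\nu}\HH_Y].
\]
Multiplication by $\theta$ is a map $i_*\HH_{M_G}=i_*\one\wedge\HH_Y\to\Sigma^{2\nu,\nu}\HH_Y$. Taking direct images with compact support on $B$, we get a Gysin map
\[
\theta_*:C(M)\longrightarrow\Sigma^{2\nu,\nu}C(U\times V).
\]
Consider the element
\[
\omega:=\theta_*\,\epsilon^*(\alpha^{\boxtimes p})\in[\sph,\Sigma^{2(pc+\nu),\,pc+\nu}C(U\times V)].
\]

\textbf{I.} (\emph{Weight counting}) The variety $Y$ is a vector bundle of rank $\nu+e$ over $U\times B$. Hence $C(U\times V)\cong\Sigma^{-2(\nu+e),-(\nu+e)}C(U)$, and $\omega$ lies in a group isomorphic to $[\sph,\Sigma^{2(pc-e),\,pc-e}C(U)]$. The inequality $(p-1)b<e$ is the same as $pc-e<p(c-b)+b$. So $\omega=0$ by Lemma~\ref{l:2}.

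\textbf{II.} (\emph{Restriction to the zero section}) The zero section $U\times B\subset Y$ is closed and contained in $M_G$. On it, $i_*\one$ restricts to $\one$, and $\theta$ restricts to the reduction modulo $p$ of \eqref{e:mdeg},
\[
\theta_0=(\deg\xi)\,\hbar^\nu+\sum_{i\ge1}\xi_i\,\hbar^{\nu-i}.
\]
So the restriction of $\omega$ to the zero section is $\theta_0$ times the restriction of $\epsilon^*(\alpha^{\boxtimes p})$. On the zero section $\epsilon$ is the diagonal. Composing with $\Delta:\sigma\to\sph$, we deduce from $\omega=0$ that
\begin{equation}\label{e:rel}
\theta_0\cdot\operatorname{St}(\alpha)=0 .
\end{equation}

By Lemma~\ref{l:1}, no power of $\hbar$ beyond $\hbar^{pc+\nu}$ occurs in this product. As $w>pc+\nu$, the relation \eqref{e:rel} holds in the untruncated module
\[
H_c^{*,*}(U)[\hbar]\oplus H_c^{*,*}(U)[\hbar]\,u
\]
over the ring $(\CH^*(U)/p)[\hbar]$. The classes $\xi_i$ are nilpotent and $\deg\xi$ is a unit, so $\theta_0$ becomes invertible once $\hbar$ is inverted. Since $\hbar$ acts injectively on the module, $\operatorname{St}(\alpha)=0$. Lemma~\ref{l:1} now gives $\alpha=0$. \qed

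\section{Conclusion of the proofs}

\subsection{From the cone to the variety}

\begin{lemma}\label{l:3}
Let $X$ be projective, $Z\subset X$ closed, and $U\to X\setminus Z$ a torsor under a split torus. If $H^{*,b}_c(U)=0$ for all $b<\kappa$, then $H^{a,b}(X)\to H^{a,b}(Z)$ is an isomorphism for all $a$ and all $b<\kappa$.
\end{lemma}

\begin{proof}
Let $U_1\to U_0$ be a $\gm$-torsor. It is the complement of the zero section in a line bundle, so there is an exact sequence
\[
H_c^{a-2,b-1}(U_0)\longrightarrow H_c^{a,b}(U_0)\longrightarrow H_c^{a+1,b}(U_1).
\]
By (A) and induction on $b$, vanishing in weights less than $\kappa$ passes from $U_1$ to $U_0$. Applying this once for each factor of the torus, we get $H_c^{*,b}(X\setminus Z)=0$ for $b<\kappa$. The lemma follows from the exact sequence
\[
H^{a,b}_c(X\setminus Z)\to H^{a,b}(X)\to H^{a,b}(Z)\to H_c^{a+1,b}(X\setminus Z).\qedhere
\]
\end{proof}

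\subsection{Proof of Theorem~\ref{t:1}}
We may assume that $\beta$ is a sum of classes of rational curves, since otherwise $\gamma_\beta=0$. Use the notation of \S\ref{ss:graph}, and put $\ell_j:=\la c_1(L_j),\beta\ra$. Each $f_j$ has positive degree in every group of variables, so $\delta_i\le\ell_j<p$. Proposition~\ref{p:2} then shows that $\gamma_\beta\in\zz_{(p)}$, and that $p\nmid\deg[N_\beta]$ if $\gamma_\beta$ is a unit.

If $Z=X$ there is nothing more to prove. Otherwise let $U:=\widehat X\setminus\{f_1=\dots=f_r=0\}$. By the same positivity of degrees, $U$ lies in $\widehat X^\circ$. So it is a torsor over $X\setminus Z$ under a split torus, and in particular smooth. For $x\in A\times V$, the polynomial $f_j(x(z))$ has degree at most $\ell_j$. Proposition~\ref{p:1}, applied to the part of $N_\beta$ over $U$, shows that $U$ is $(p,e)$-ruled with
\[
e=\la c_1(X),\beta\ra-\sum_j\ell_j=\la c_1(X)-c_1(E),\beta\ra .
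\]
Theorem~\ref{t:3} and Lemma~\ref{l:3} finish the proof. \qed

\begin{remark}
The assumption on rational curves served only to identify $\deg[N_\beta]$ with a Gromov--Witten invariant. For an \emph{arbitrary} smooth projective $X\subset P$, the isomorphism of Theorem~\ref{t:1} holds whenever $p>\la c_1(L_j),\beta\ra$ for all $j$ and $p\nmid\deg[N_\beta]$.
\end{remark}

\subsection{Proof of Theorem~\ref{t:2}}
Let $U:=\af^n\setminus\{f_1=\dots=f_r=0\}$. We claim that $H_c^{*,b}(U)=0$ for $b<\kappa_p$. We may assume that $U$ is non-empty. The extension $k(\mu_p)/k$ has degree prime to $p$, so by the transfer, base change to $k(\mu_p)$ is injective on $H_c^{*,*}(U)$. We may thus also assume $\mu_p\subset k$.

Apply Proposition~\ref{p:1} with
\[
\widehat X=A=\af^n,\qquad\delta=\Bigl\lfloor\frac{p-1}d\Bigr\rfloor,\qquad\ell_j=d_j\delta,\qquad N=U\times V .
\]
Here $\deg[N]=1$ and $e_0=n\delta$. So $U$ is $(p,(n-D)\delta)$-ruled, and the claim follows from Theorem~\ref{t:3}.

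We have $\kappa_p<n$, and $H_c^{a,b}(\af^n)=H^{a-2n,b-n}(k)=0$ for $b<n$. The localization sequence for $U\subset\af^n$ therefore gives (1). In the homogeneous case $U$ is a $\gm$-torsor over the complement of $Z$ in $\pp^{n-1}$, and Lemma~\ref{l:3} gives (2). \qed

\subsection{Proof of Corollaries~\ref{c:2} and \ref{c:3}}
For Corollary~\ref{c:2} we may assume $\iota>D$. Let $g_s$ be the coefficient of $q^s$ in the quantum period, so that $g_0=1$. Put $\delta:=\lfloor(p-1)/d\rfloor$. By Proposition~\ref{p:2}, $g_s\in\zz_{(p)}$ for $s\le\delta$. Let $s_p$ be the largest $s\le\delta$ for which $g_s$ is a unit at $p$.

A Fano manifold contains a free rational curve \cite{Ko}, and its multiple covers are free. By Proposition~\ref{p:2} again, $g_s>0$ for infinitely many $s$. Hence $s_p\to\infty$ as $p\to\infty$.

Suppose that $s_p+I\le\delta$. The coefficient of $q^{s_p+I}$ in the differential equation gives
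\[
R_I(s_p)\,g_{s_p}\equiv0\pmod p .
\]
For large $p$, this forces $vs_p\equiv t\pmod p$ for one of the finitely many roots $t/v$ of $R_I$, where $1\le v\le m$. Since $vs_p-t>0$ for large $p$, we get $s_p\ge(p+t)/v$. Together with the alternative $s_p>\delta-I$, this shows that
\[
\liminf_{p\to\infty}\frac{s_p}{p-1}\ge\frac1{\max(d,m)} .
\]
Some class $\beta$ with $\la h,\beta\ra=s_p$ has $\gamma_\beta\not\equiv0\pmod p$. Theorem~\ref{t:1} applies to it and gives the isomorphism for $b<(\iota-D)s_p/(p-1)$. For large $p$ this includes every integer $b<(\iota-D)/\max(d,m)$.

For Corollary~\ref{c:3}, the ample divisor $Z$ is very ample, since $X$ is smooth and toric. Embed $X$ by $|Z|$, so that $Z$ is a hyperplane section. Let $s$ be the largest integer with $s\la Z,\beta\ra\le p-1$. Under our assumption the mirror transformation of $X$ is trivial, and the toric mirror theorem \cite{G2} gives
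\[
\gamma_{s\beta}=\frac1{\prod_i\la D_i,s\beta\ra!},
\]
where the $D_i$ are the toric divisors. This number is the reciprocal of an integer and lies in $\zz_{(p)}$, so it is a unit. Apply Theorem~\ref{t:1} to $s\beta$, and note that $s/(p-1)\to1/\la Z,\beta\ra$ as $p\to\infty$. \qed

\end{document}
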